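\documentclass[a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz-cd,hyperref}
\setenumerate[1]{label=(\roman*)}

\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\fr}{\mathfrak}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\BBlock}{\operatorname{B\widetilde{Diff}}}
\DeclareMathOperator{\oH}{H}
\DeclareMathOperator{\oB}{B}
\DeclareMathOperator{\oO}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\BhAut}{BhAut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
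\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\id}{id}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{nthm}{Theorem}
\theoremstyle{remark}
\newtheorem*{nrem}{Remark}

\begin{document}

\title[Stability of slope two for automorphisms of manifolds]{Rational homological stability of slope two for\\ automorphisms of simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be any compact simply connected manifold of dimension $2n\ge6$ with nonempty boundary. We show that the rational homology of the classifying spaces of homotopy automorphisms and of block diffeomorphisms of $M\sharp(S^n\times S^n)^{\sharp g}$, relative to the boundary, is independent of $g$ in degrees $*\le 2g-3$ if $n$ is odd, and in degrees $*\le 2g-1$ if $n$ is even and $g\ge11$. For $M=D^{2n}$ this doubles the slope of a range due to Krannich, and we show that neither bound can be improved.
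\end{abstract}

\maketitle

Let $M$ be a compact simply connected smooth $2n$-manifold with nonempty boundary. We write $W_{g,1}=D^{2n}\sharp(S^n\times S^n)^{\sharp g}$ and form the boundary connected sums $M_g=M\natural W_{g,1}$ at a fixed boundary component. An automorphism of $M_g$ that fixes the boundary extends over $M_{g+1}$. For homotopy automorphisms and block diffeomorphisms, this gives stabilisation maps
\begin{equation}\label{stab}
\BhAut_\partial(M_g)\lra\BhAut_\partial(M_{g+1})\quad\text{and}\quad\BBlock_\partial(M_g)\lra\BBlock_\partial(M_{g+1}).
\end{equation}
The analogous maps for diffeomorphism groups satisfy homological stability for every such $M$ of dimension at least $6$, by a theorem of Galatius and Randal-Williams \cite{GRW}. The known results on \eqref{stab} concern special manifolds. Berglund and Madsen \cite{BM} proved rational stability with slope $1/2$ for $M=D^{2n}$, and Grey \cite{Grey} extended this to certain connected sums of products of spheres. Krannich \cite[Thm\,A]{Krannich} raised the slope to $1$.

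\begin{nthm}[Krannich]
Let $M=D^{2n}$, with $2n\ge4$ for the first map in \eqref{stab} and $2n\ge6$ for the second. Both maps are rational homology isomorphisms in degrees $*\le g-1$ if $n$ is odd and in degrees $*\le g-2$ if $n$ is even.
\end{nthm}

We remove the restriction on $M$ and double the slope. Set $c=1$ for odd $n$ and $c=0$ for even $n$, and put
\[N_g=\begin{cases}2g-3&\text{if $n$ is odd,}\\ 2g-1&\text{if $n$ is even and $g\ge11$,}\\ g-1&\text{if $n$ is even and $g\le10$.}\end{cases}\]

\begin{bigthm}\label{main}
Let $M$ be a compact simply connected smooth $2n$-manifold with nonempty boundary, and let $g\ge3-c$. For $2n\ge4$, the map
\[\oH_*(\BhAut_\partial(M_g);\bfQ)\lra\oH_*(\BhAut_\partial(M_{g+1});\bfQ)\]
is bijective for $*\le N_g$ and surjective for $*=N_g+1$. For $2n\ge6$, the same holds for
\[\oH_*(\BBlock_\partial(M_g);\bfQ)\lra\oH_*(\BBlock_\partial(M_{g+1});\bfQ).\]
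\end{bigthm}

\begin{nrem}
The range does not depend on $M$, and $\partial M$ need be neither connected nor simply connected. For general $M$, we know of no earlier stability result for \eqref{stab}, in any range.
\end{nrem}

\subsection*{Optimality}
In every dimension, the bounds $2g-3$ and $2g-1$ are the best possible.

\begin{bigthm}\label{sharp}
For $M=D^{2n}$ and every even $g\ge12$, neither map in Theorem~\ref{main} is injective in degree $N_g+1$.
\end{bigthm}

Moreover, no single manifold $M$ admits a range of slope greater than $2$; see the end of Section~\ref{sec:sharp}. We do not determine the optimal range when $n$ is even and $g\le10$.

\subsection*{Method and earlier work}
As in \cite{BM} and \cite{Krannich}, we map to an arithmetic group, express the homology of the fibre by Schur functors, and apply invariant theory. Two further ingredients are needed.

The first is Theorem~\ref{arith}, which doubles the range of Borel's vanishing theorem for the arithmetic groups that occur. Li and Sun \cite{LS} used Franke's work \cite{Franke} to treat all congruence subgroups in degrees below the rank, and we follow their scheme. Above the rank there are automorphic forms that contribute at deeper level. They are singular, or of low rank, in the sense studied by Resnikoff, Freitag \cite{Freitag}, Howe \cite{HoweRank} and Li \cite{Li}. We borrow from that theory the use of degenerate Fourier coefficients, and exclude these forms by a sign. For the $L^2$-cohomology of $\Sp_{2g}(\bfZ)$ with trivial coefficients, stability below degree $2g-2$ was derived from Arthur's classification by Ta\"ibi \cite[Appendix]{HT}.

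The second is control over the dependence on $g$ for general $M$. Berglund and Zeman \cite{BZ}, and for simply connected boundary Berglund and Stoll \cite{BS}, describe such classifying spaces by arithmetic groups and Lie models. Our passage to a virtually nilpotent cover follows them. The compatibility with boundary connected sums in \cite{BS} assumes a spherical boundary and a semisimplicity condition. We avoid both by a rational splitting of $M$ and a cancellation lemma.

\numberwithin{equation}{section}

\section{Arithmetic groups beyond Borel's range}\label{sec:arith}

Let $\epsilon=(-1)^n$ and let $H(g)$ be the rational hyperbolic $\epsilon$-symmetric form with standard basis $e_1,f_1,\dots,e_g,f_g$. Let $G_g$ be $\oO_{g,g}(\bfZ)$ if $\epsilon=1$, and the subgroup of $\Sp_{2g}(\bfZ)$ preserving $\sum x_iy_i\bmod 2$ if $\epsilon=-1$. It contains $\GL_g(\bfZ)$. For $g\ge2$, the $G_g$-orbit of a primitive vector is well known to depend only on the value of the quadratic form, so it meets $H(1)$. By induction,
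\begin{equation}\label{move}
\text{any $j<g$ vectors of $H(g)$ can be moved into $H(j)$ by an element of $G_g$.}
\end{equation}

Let $V=V_0\oplus H(g)$ be a nondegenerate rational $\epsilon$-symmetric form of dimension $m$. Write $\bfG=\bfG(V)$ for its isometry group, $G=\bfG(\bfR)$, $K\le G$ for a maximal compact subgroup, and $\fr g=\fr k\oplus\fr p$ for the complexified Cartan decomposition. An algebraic representation of $\bfG$ has \emph{polynomial degree $\le k$} if each irreducible summand occurs in $V^{\otimes j}$ for some $j\le k$. In degrees $\le2g$, the ring of invariant forms $B^*(V)=(\Lambda^*\fr p^\vee)^K$ is polynomial on the odd Chern forms if $\epsilon=-1$ and on the Pontryagin forms if $\epsilon=1$. Hence
\begin{equation}\label{forms}
B^i(V\oplus H(1))\lra B^i(V)\text{ is bijective for }i\le2g.
\end{equation}

\begin{thm}\label{arith}
Let $g\ge3-c$, let $\Gamma\le\bfG(\bfQ)$ be an arithmetic subgroup containing $G_g$, and let $E$ be a finite-dimensional complex algebraic representation of $\bfG$. The natural map
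\[B^i(V)\otimes E^{\bfG}\lra\oH^i(\Gamma;E)\]
is injective for $i\le N_g+1$. It is surjective for $i\le N_g$, where in the case $\epsilon=1$ and $i\ge g$ we assume that $E$ has polynomial degree $<2g-2$.
\end{thm}

Since $\Gamma$ contains $G_g$, it meets every component of $G$ and is Zariski dense in $\bfG$. By the congruence subgroup property \cite{BMS,Kneser}, it has a normal subgroup $\Gamma_0$ of finite index that is the isomorphic image of a congruence subgroup of $\Sp(V)$ or $\operatorname{Spin}(V)$.

Suppose $\epsilon=1$. By \cite[Thms\,1.4, 1.7]{LS}, the map $(\Lambda^i\fr p^\vee)^{K^0}\otimes E^{G^0}\to\oH^i(\Gamma_0;E)$ is bijective for $i<g$ and injective for $i=g$. For $i<g$ the first factor is $B^i(V)$. Taking $\Gamma$-invariants proves the theorem for $i<g$, and entirely for $g\le10$.

From now on $E$ is irreducible, and \emph{if $\epsilon=1$ we assume that $g\ge11$ and that $E$ has polynomial degree $<2g-2$}. Twisting by the determinant replaces the length $j$ of the first column of a Young diagram by $m-j$. So for $\epsilon=1$,
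\begin{equation}\label{untwisted}
\text{if $E$ has highest weight $(k_1,k_2,0,\dots,0)$, then $E\subset V_\bfC^{\otimes(k_1+k_2)}$.}
\end{equation}

\subsection{Automorphic forms}
Let $\cA$ be the $(\fr g,K)$-module of automorphic forms on $\Gamma\backslash G$ whose generalised infinitesimal characters occur in $E^\vee$, and let $\cA^2\subset\cA$ consist of the square-integrable ones.

\begin{thm}[Franke]\label{franke}
We have $\oH^*(\Gamma;E)\cong\oH^*(\fr g,K;\cA\otimes E)$. The module $\cA/\cA^2$ has a finite filtration whose quotients are summands of finite sums of normalised induced modules
\begin{equation}\label{induced}
\operatorname{Ind}_P^G(\sigma\otimes e^\lambda\otimes\bfC[\fr a]).
\end{equation}
Here $P$ is the stabiliser of a nonempty flag of nonzero rational isotropic subspaces, with nilradical $\fr n$ and Levi quotient $L$, and $A=\exp\fr a$ is the split component of $L$. The real part of $\lambda\in\fr a_\bfC^\vee$ pairs nonnegatively with the roots of $\fr n$, and $\sigma$ is an irreducible subrepresentation of $L^2(\Gamma_LA\backslash L)$, where $\Gamma_L$ is the image of $\Gamma\cap P$.
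\end{thm}

For $\Gamma_0$ this is \cite[Thms\,14, 18]{Franke}. In the formulation of \cite[Sect.\,3]{LS}, the filtration and the description of its quotients involve only constant terms and Eisenstein series, and depend on no choices. They are thus compatible with the action of $\Gamma/\Gamma_0$, and the statement above follows by inducing from $G^0$ to $G$ and taking invariants.

We also use the classification of Vogan and Zuckerman \cite{VZ}. Let $\pi$ be an infinite-dimensional irreducible unitary representation of $G$ with $\oH^i(\fr g,K^0;\pi\otimes E)\ne0$. Then $\pi|_{G^0}$ is a sum of conjugates of a module $A_{\fr q}(\chi)$. Here $\fr q=\fr l\oplus\fr u$ is the sum of the nonnegative eigenspaces of some $0\ne x\in\sqrt{-1}\operatorname{Lie}(K)$, the character $\chi$ of $\fr l$ is a highest weight of $E^\vee\cong E$, and
\[i\ge R_{\fr q}=\dim(\fr u\cap\fr p).\]
Let $I\subset V_\bfC$ be the sum of the positive eigenspaces of $x$. It is isotropic, of dimension $t=r+s$, where $r$ and $s$ are the dimensions of its intersections with the two $K$-isotypic summands of $V_\bfC$. The highest weight of $E$ has at most $t$ nonzero entries. (If $\ker x$ is a definite plane, first perturb $x$ to make it invertible, which does not change $\fr q$.) Counting eigenvalues of $x$ on $\fr p$ gives
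\begin{align}
R_{\fr q}&\ge t(\ell-t)+\tbinom{r+1}2+\tbinom{s+1}2&&\text{if $\epsilon=-1$ and $m=2\ell$,}\label{Rsp}\\
R_{\fr q}&\ge rm_-+sm_+-3rs\ge\tfrac t4\min(m_+,m_-)&&\text{if $\epsilon=1$ and $V$ has signature $(m_+,m_-)$.}\label{Ro}
\end{align}
The last inequality uses $2r\le m_+$ and $2s\le m_-$.

\subsection{Square-integrable forms}
Identify $\fr g$ with $\Lambda^2V_\bfC$ if $\epsilon=1$ and with $\Sym^2V_\bfC$ if $\epsilon=-1$. For an isotropic subspace $J\subset V_\bfC$ with basis $(v_i)$, the products $v_iv_j\in\fr g$ commute. Let $D_J\in U(\fr g)$ be the Pfaffian of the matrix $(v_iv_j)$ if $\epsilon=1$, and its determinant if $\epsilon=-1$. The $D_J$ with $\dim J$ fixed span an $\operatorname{Ad}(G)$-invariant subspace. Hence they all annihilate a function on $G$ by right differentiation if and only if they all do so by left differentiation.

\begin{lem}\label{ann}
With $\pi$ and $t$ as above, $D_J$ annihilates $\pi$ whenever $\dim J=2t+2-c$.
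\end{lem}

\begin{proof}
The module $A_{\fr q}(\chi)$ is the value of a derived Zuckerman functor on a module $U(\fr g)\otimes_{U(\fr q')}\bfC$, where $\fr q'$ is the stabiliser of an isotropic flag whose largest member $I'$ has dimension $t$. These functors can only enlarge annihilators \cite[Sect.\,6.3]{Wallach}. By $\operatorname{Ad}$-invariance, it suffices to see that every $D_J$ kills the generator $1\otimes1$.

Choose the basis of $J$ so that at most $t$ of its vectors lie outside $I'^\perp$. Every monomial of $D_J$ then has a factor $v_iv_j$ with $v_i,v_j\in I'^\perp$. This factor lies in $\fr q'$ and acts nilpotently on $V_\bfC$, so every character of $\fr q'$ vanishes on it. As the factors commute, the monomial kills $1\otimes1$.
\end{proof}

For $\epsilon=1$, write $s_y$ for the reflection in an anisotropic vector $y$.

\begin{lem}\label{sign}
Let $\epsilon=1$ and let $Z_0\subset V_\bfR$ be negative definite of dimension $\ge9$. Let $\phi$ be a smooth function on $\Gamma\backslash G$ such that
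\begin{enumerate}
\item $\phi(hs_y)=-\phi(h)$ for all $h\in G$ and $0\ne y\in Z_0$, and
\item for some $t\le2$, all $D_J$ with $\dim J=2t+2$ annihilate $\phi$.
\end{enumerate}
Then $\phi=0$.
\end{lem}

\begin{proof}
We induct on $t$. If $t=0$, then $\phi$ is locally constant, hence constant, hence zero by (i). For $t>0$ we prove (ii) for $t-1$. All derivatives are taken on the left. By Zariski density of $\Gamma$, it suffices to show $D_J\phi=0$ for $J=\langle e_1,\dots,e_{2t}\rangle$.

Expand $\phi=\sum_\beta\phi_\beta$ in a Fourier series along $\exp(\Lambda^2J_\bfR)$, indexed by rational alternating forms $\beta$ on $J$. The operator $D_J$ acts on $\phi_\beta$ by a multiple of the Pfaffian of $\beta$, so we must show that $\phi_\beta=0$ for nondegenerate $\beta$.

Choose a symplectic basis $a_1,b_1,\dots,a_t,b_t$ for $\beta$. Put $J_1=\langle a_1,\dots,a_t\rangle$ and $V'=H(2t)^\perp$, and let $U$ be the unipotent group with Lie algebra $\Lambda^2J\oplus(J_1\wedge V')$. Its commutator subgroup lies in $\exp(\Lambda^2J_1)$, on which $\beta$ is trivial. So $\phi_\beta$ is a sum of Fourier coefficients
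\[\phi_\xi(h)=\int_{(\Gamma\cap U)\backslash U}\phi(uh)\,e^{-2\pi\sqrt{-1}\,\xi(\log u)}\,du\]
for rational characters $\xi$ of $\operatorname{Lie}(U)$ extending $\beta$. Each $\phi_\xi$ again satisfies (i) and (ii). Set
\[Z'=\{v\in V'\mid\xi(J_1\wedge v)=0\}\quad\text{and}\quad Z=Z'\oplus J_1.\]
Then $Z$ has codimension at most $4t\le8$ in $V$. By \eqref{move}, $Z'$ contains a $G_{g-2t}$-translate of a standard summand $H(g-3t)$, and $g-3t\ge5$. In particular there is a negative vector $y_1\in Z'$ with $s_{y_1}\in\Gamma$. This reflection normalises $U$ and fixes $\xi$, so $\phi_\xi$ is left invariant under it.

Let $v,v'$ span an isotropic plane in $Z'_\bfC$ and apply $D_{J\oplus\langle v,v'\rangle}$ to $\phi_\xi$. The elements $a_i\wedge v$, $a_i\wedge v'$, $a_i\wedge a_j$, and $a_i\wedge b_j$ for $i\ne j$, all kill $\phi_\xi$, whereas $a_i\wedge b_i$ acts by a nonzero scalar. Only one monomial of the Pfaffian survives, and (ii) gives $(v\wedge v')\phi_\xi=0$. Such elements span $\Lambda^2Z'_\bfC$, because the form on $Z'$ has rank at least $10$. As $J_1\wedge Z\subset\ker\xi$, the function $\phi_\xi$ is left invariant under the connected group with Lie algebra $\Lambda^2Z_\bfR$.

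This group acts on the connected space of negative lines in $Z_\bfR$. Its orbits are open, since $(y\wedge y')y=\pm\langle y,y\rangle y'$ for $y'\perp y$, so the action is transitive. Conjugating $s_{y_1}$, we find that $\phi_\xi$ is left invariant under $s_y$ for every negative $y\in Z_\bfR$. Given $h\in G$, choose $0\ne y\in hZ_0\cap Z_\bfR$. Then
\[\phi_\xi(h)=\phi_\xi(s_yh)=\phi_\xi(hs_{h^{-1}y})=-\phi_\xi(h).\qedhere\]
\end{proof}

\begin{prop}\label{discrete}
If $\pi\subset\cA^2$ is irreducible and infinite-dimensional, then $\oH^i(\fr g,K;\pi\otimes E)=0$ for $i\le N_g$.
\end{prop}

\begin{proof}
Suppose not, so that $R_{\fr q}\le i\le N_g$.

\emph{The symplectic case.} By \eqref{Rsp}, $R_{\fr q}\ge t(\ell-t)+t(t+2)/4$. This concave function of $t$ exceeds $2\ell-3$ at $t=2$ and at $t=\ell$. So $t=1$ and $\ell\le R_{\fr q}\le2g-3$, which forces $g\ge3$. Up to complex conjugation, $\fr u\cap\fr p$ lies in the holomorphic part of $\fr p$, and $\pi$ is a lowest weight module with lowest $K$-type $\varrho=\Sym^{\ell+k}\otimes\det$, where $(k,0,\dots,0)$ is the highest weight of $E$. Thus $\pi$ gives a nonzero holomorphic Siegel modular form
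\[F(\tau)=\textstyle\sum_{T\in\Sym^2\bfQ^\ell}a(T)\,e^{2\pi\sqrt{-1}\operatorname{tr}(T\tau)}\]
of weight $\varrho$ for $\Gamma$. We use a symplectic basis of $V$ that ends with the one of $H(g)$. The coefficients satisfy $a(uTu^{\mathsf T})=\varrho(u)a(T)$ for $u$ in an arithmetic subgroup $\Gamma_1\le\GL_\ell(\bfQ)$ containing $1\times\GL_g(\bfZ)$.

Suppose $a(T)\ne0$. By Lemma~\ref{ann}, $T$ has rank at most $2$. As $g\ge3$, we may act by $\GL_g(\bfZ)$ to make the last row and column of $T$ zero. Then $T$ is fixed by every $u$ that is the identity on $\bfQ^{\ell-1}$. The unipotent such $u$ in $\Gamma_1$ form a lattice of rank $\ell-1$, and invariance under it forces $a(T)\in\Sym^{\ell+k}(\bfC^{\ell-1})\otimes\det$. But $\operatorname{diag}(1,\dots,1,-1)\in\Gamma_1$ fixes $T$ and acts on this subspace by $-1$, a contradiction.

\emph{The orthogonal case.} By \eqref{Ro} we have $R_{\fr q}\ge2g$ if $t\ge8$, or if $t=2$ and $rs=0$. For $3\le t\le7$ we have $R_{\fr q}\ge tg-3t^2/4\ge2g$. Hence $r,s\le1$, and after negating the form if necessary we may assume $r=1$. Let $Z_0$ be the kernel of $x$ on the negative definite $K$-summand of $V_\bfR$. It has dimension $m_--2s\ge9$, and $\oO(Z_0)\le K$ commutes with $x$.

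A nonzero cohomology class is a $K$-map $\kappa\colon\Lambda^i\fr p\otimes E^\vee\to\pi$. By the computation of the cohomology of $A_{\fr q}(\chi)$ in \cite[Sects\,3, 5]{VZ}, there is a vector
\[z\in\Lambda^{R_{\fr q}}(\fr u\cap\fr p)\otimes\big(\Lambda^{i-R_{\fr q}}(\fr l\cap\fr p)\big)^{\fr l\cap\fr k}\otimes(E^\vee)^{\fr u}\]
with $\kappa(z)\ne0$. The group $\oO(Z_0)$ acts on the first factor by the determinant, since $\fr u\cap\fr p$ is the sum of $r=1$ copies of $Z_0\otimes\bfC$ and a trivial representation. It acts trivially on the third factor, which lies in a tensor power of $I$ by \eqref{untwisted}. For the second factor, note that $i-R_{\fr q}\le2g-1-m_-$ if $s=0$ and $i-R_{\fr q}\le2$ if $s=1$. Either way $i-R_{\fr q}<\dim Z_0$, and $\SO(Z_0)$-invariant tensors of order less than $\dim Z_0$ are $\oO(Z_0)$-invariant.

So $\phi=\kappa(z)$ satisfies condition (i) of Lemma~\ref{sign}. It satisfies (ii) by Lemma~\ref{ann}, and therefore vanishes, a contradiction.
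\end{proof}

\subsection{Induced modules}

\begin{prop}\label{eisenstein}
We have $\oH^i(\fr g,K;\cA/\cA^2\otimes E)=0$ for $i\le N_g$.
\end{prop}

\begin{proof}
Suppose that a module \eqref{induced} has cohomology in a degree $i\le N_g$. Let $J$ be the largest member of the flag, $a=\dim J$, and $V'=J^\perp/J$. Then $L$ is a product of general linear groups and of $G'=\bfG(V')(\bfR)$. Let $\sigma'$ be the $G'$-factor of $\sigma$. We have
\begin{equation}\label{dimn}
\dim\fr n\ge a(m-2a)+a(a-\epsilon)/2,
\end{equation}
and the right side is concave in $a$.

By Shapiro's lemma and Kostant's theorem \cite[III.3.1--3.3]{BW}, there is an irreducible $L^0$-summand $F\subset\oH^j(\fr n;E)$ such that $\sigma$ has cohomology with coefficients in $F$ in a degree $\le i-j$. In standard coordinates, $F$ has highest weight $y-\rho$, where
\[y=(y_1,\dots,y_a;z_1,z_2,\dots)\]
is a Weyl translate of $\chi+\rho$ for a highest weight $\chi$ of $E$. Moreover $y|_{\fr a}=-\lambda$, and $j$ is the number of roots $\alpha$ of $\fr n$ with $\langle y,\alpha\rangle<0$.

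Let $\iota$ be the involution that reverses the coordinates in each general linear block and negates the remaining ones. It permutes the roots of $\fr n$. As $\sigma$ is unitary, $F$ is self-dual on each special linear factor \cite[II.6.12]{BW}, so $y+\iota y=-2\lambda$. Hence $\langle y,\alpha\rangle+\langle y,\iota\alpha\rangle\le0$ for each root $\alpha$ of $\fr n$. Neither term is zero, so
\begin{equation}\label{half}
j\ge\tfrac12\dim\fr n.
\end{equation}
The inequality is strict if $\epsilon=-1$, because $\iota$ then fixes a root of $\fr n$.

For $a=1$ we can be more precise. Here $y_1\le0$, so $j=\dim\fr n-k$, where $k$ is the number of $z_l$ with $|z_l|>|y_1|$. These $z_l$ are, up to sign, the first $k$ entries of $\chi+\rho$, so the highest weight of $F$ on $G'$ has at least $k$ nonzero entries. Thus $k=0$ if $\sigma'$ is a character. Otherwise $k\le t'$ and $i\ge j+R'$, where $t'$ and $R'$ are the numbers $t$ and $R_{\fr q}$ attached to $\sigma'$.

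\emph{The symplectic case.} If $a\ge2$, evaluating \eqref{dimn} at $a=2$ and $a=\ell$ gives $\dim\fr n\ge4\ell-6$, so $i\ge j>2\ell-3$. If $a=1$, then $R'\ge t'$ by \eqref{Rsp}, so $i\ge\dim\fr n=2\ell-1$. Both contradict $i\le2g-3$.

\emph{The orthogonal case.} Here $m\ge22$ and $i<m$. If $a\ge3$, then $\dim\fr n\ge\min(3m-15,m(m-2)/8)\ge2m$, contradicting \eqref{half}. So $a\le2$, with $j=m-2-k$ if $a=1$ and $j\ge m-3$ if $a=2$. If $\sigma'$ is infinite-dimensional, then $R'\ge t'+2\ge3$ by \eqref{Ro}, since $V'$ has Witt index at least $9$. This gives $i\ge m$ for both values of $a$.

So $\sigma'$ is a character, $i-j\le2$, and the identity component of $G'$ acts trivially on $F$. Consequently the $z_l$ are the smallest entries of $\rho$, the weight $\chi$ has at most $a$ nonzero entries, and $|y_l|>z_1$ for $l\le a$. Kostant's generator of $F$ is the product of the duals of the root vectors with $\langle y,\alpha\rangle<0$ and an extremal vector of $E$. The latter is fixed by $G'$, by \eqref{untwisted}. Each negative $y_l$ contributes a factor $\Lambda^{m-2a}V'$ to the former, and all its other factors are fixed by $G'$. At least one $y_l$ is negative, as $y_1+\dots+y_a\le0$, and two would give $j\ge2(m-4)\ge m$. Hence $G'$ acts on $F$ by the determinant.

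The symmetric space of $G'$ has no forms of degree $1$ or $2$ invariant under the identity component, so $i-j\le2$ forces $\sigma'=\det$. But by \eqref{move}, $G_g$ contains a reflection fixing $J$ pointwise. Its image in $\Gamma_L$ is an element of $G'$ of determinant $-1$, so no nonzero function on $\Gamma_L\backslash L$ transforms under $G'$ by the determinant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{arith}]
By Theorem~\ref{franke} and Proposition~\ref{eisenstein},
\begin{equation}\label{L2}
\oH^i(\fr g,K;\cA^2\otimes E)\lra\oH^i(\Gamma;E)\text{ is bijective for $i\le N_g$ and injective for $i=N_g+1$.}
\end{equation}
The module $\cA^2$ is the direct sum of the constants and of infinite-dimensional irreducible modules. The constants contribute $\oH^i(\fr g,K;E)$. This is $B^i(V)\otimes E^{\bfG}$, since for $\epsilon=1$ our assumption excludes $E=\det$. The other summands contribute nothing for $i\le N_g$, by Proposition~\ref{discrete}.
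\end{proof}

\section{Mapping class groups and cancellation}\label{sec:mcg}

From now on homology has rational coefficients. We let $X_g$ be either $\BhAut_\partial(M_g)$ with $n\ge2$ (the \emph{homotopy case}) or $\BBlock_\partial(M_g)$ with $n\ge3$ (the \emph{block case}). We identify $\oH_n(W_{g,1})$ with $H(g)$. Every element of $G_g$ is induced by a homotopy automorphism of $W_{g,1}$ fixing the boundary, and by a diffeomorphism if $n\ge3$ (see \cite[Sect.\,5]{BM}).

Let $S_g\subset\oH_n(M_g)$ be the image of the rational Hurewicz map in the homotopy case. In the block case, let it be the subspace of this image on which the Pontryagin character $\operatorname{ph}(M_g)$ vanishes. Then $S_g=S_0\oplus H(g)$, and the radical $R$ of the intersection form on $S_g$ is independent of $g$. We fix a complement $V_0\subset S_0$ of $R$ and put $V_g=V_0\oplus H(g)\cong S_g/R$. The group $\pi_1X_g$ preserves the flag
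\begin{equation}\label{flag}
0\subset R\subset S_g\subset\widetilde{\oH}_*(M_g).
\end{equation}
So it acts on $V_g$, and on the vector space $Q=R\oplus\widetilde{\oH}_*(M_g)/S_g$, which is independent of $g$. Let $\Lambda_g$ be its image in $\GL(Q)$, and let $\Gamma_g\le\bfG(V_g)(\bfQ)$ be the image of the kernel of $\pi_1X_g\to\Lambda_g$. Then $G_g\le\Gamma_g$. Passing to covering spaces gives fibre sequences
\begin{equation}\label{fibrations}
X_g'\lra X_g\lra\oB\Lambda_g\quad\text{and}\quad T_g\lra X_g'\lra\oB\Gamma_g,
\end{equation}
compatible with stabilisation. The next lemma disposes of the first one. The first step of its proof adapts the transitivity argument of \cite{GRW}.

\begin{lem}\label{cancel}
For $g\ge2$, the inclusion $\Lambda_g\subset\Lambda_{g+1}$ is an equality.
\end{lem}

\begin{proof}
If $n=2$, then $Q=R\oplus\oH_3(M)$ comes from $\oH_*(\partial M)$, so both groups are trivial. Let $n\ge3$. We work in the PL category in the homotopy case and in the smooth category in the block case. Call an automorphism of $M_{g+1}$ \emph{elementary} if it is a composite of automorphisms that are isotopic to the identity or supported in an embedded copy of some $W_{k,1}$. One of the latter kind changes a homology class only by an element of $\oH_n(W_{k,1})\subset S_{g+1}$, and fixes the classes orthogonal to $\oH_n(W_{k,1})$. So elementary automorphisms act trivially on $Q$.

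Let $e$ be the standard embedding of the last copy of $W_{1,1}$ into the interior of $M_{g+1}$. We claim that every orientation-preserving embedding $e'$ of $W_{1,1}$ into the interior equals $\psi e$ for an elementary $\psi$. By \eqref{move}, after applying an automorphism supported in $W_{g+1,1}$, the two core spheres of $e'$ have intersection number zero with those of $e$. The Whitney trick makes the cores disjoint, and after shrinking, the images of $e$ and $e'$ are disjoint. Joining them by a tube gives a copy of $W_{2,1}$, inside which they can be interchanged. This proves the claim.

In the block case, an element of $\pi_1X_{g+1}$ is represented by a diffeomorphism $f$. The claim for $e'=f^{-1}e$ gives $f\psi e=e$. So $f\psi$ is the connected sum of a diffeomorphism of $M_g$ with the identity, and $f$ acts on $Q$ by an element of $\Lambda_g$.

In the homotopy case, let $f\in\hAut_\partial(M_{g+1})$ have normal invariant $\eta\in[M_{g+1}/\partial,G/PL]$. Its restriction to the core spheres of $W_{g+1,1}$ is a homomorphism from $\bfZ^{2g+2}$ to the cyclic group $\pi_n(G/PL)$, so it is given by pairing with a single vector. By \eqref{move}, after composing $f$ with an elementary automorphism, $\eta$ is trivial on the image of $e$. It is then pulled back from some $\eta'\in[M_g/\partial,G/PL]$ along the collapse map.

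Represent $\eta'$ by a normal map $k\colon M'\to M_g$ that is a homeomorphism over the boundary and over a disc. Then $k\sharp\id_{S^n\times S^n}$ represents $\eta$, and its surgery obstruction equals that of $k$. This obstruction vanishes, so we may take $k$ to be a homotopy equivalence. Since $L_{2n+1}(\bfZ)=0$, the surgery exact sequence \cite{WallBook} provides a PL homeomorphism $\phi\colon M_{g+1}\to M'\sharp(S^n\times S^n)$ with $(k\sharp\id)\phi\simeq f$ relative to the boundary. By the claim, $\phi\psi=\phi'\sharp\id$ for an elementary $\psi$ and a PL homeomorphism $\phi'\colon M_g\to M'$. So $f$ acts on $Q$ as $k\phi'\in\hAut_\partial(M_g)$ does.
\end{proof}

\section{A Lie model}\label{sec:model}

For a degreewise nilpotent dg Lie algebra $\fr h$, let $\langle\fr h\rangle=\operatorname{MC}(\Omega_\bullet\otimes\fr h)$ be its nerve and $\exp_\bullet\fr h=\exp Z_0(\Omega_\bullet\otimes\fr h)$ the associated simplicial group. Here $\Omega_\bullet$ denotes polynomial forms on simplices.

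Triangulate $\partial M$ and choose a top-dimensional simplex $\Delta$, containing the base point, at which we stabilise. Let $\nu=d\nu'$ be a polynomial top form on $\Delta$ of integral one. Let $\Omega$ be the nonunital algebra of polynomial forms on $\partial M$ whose restriction to $\Delta$ lies in the span of $\nu'$ and $\nu$. It contains the forms vanishing on $\Delta$ as a quasi-isomorphic subalgebra. It also contains $\nu$, extended by zero, and $\nu\cdot\Omega=0$.

For a positively graded dg Lie algebra $L$ of finite type there is a natural equivalence $\langle\Omega\otimes L\rangle\simeq\map_*(\partial M,\langle L\rangle)$ \cite{Berglund}. If $\omega$ is a cycle of degree $2n-2$, then $x\mapsto x+\nu\otimes\omega$ models the operation of pinching off the sphere $\Delta/\partial\Delta$ and mapping it by $\omega$. Indeed it is exactly this operation on the forms vanishing on $\Delta$.

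Let $\mathbf L(V_g)$ be the free graded Lie algebra on $V_g$ placed in degree $n-1$, and let $\omega_g\in[V_g,V_g]$ be dual to the intersection form.

\begin{lem}\label{split}
There are a minimal Quillen model $L'$ and a Maurer--Cartan element $\mu'\in\Omega\otimes L'$ such that, compatibly with stabilisation, the inclusion $\partial M\cong\partial M_g\subset M_g$ is modelled by
\[L_g=L'*\mathbf L(V_g)\quad\text{and}\quad\mu_g=\mu'+\nu\otimes\omega_g.\]
Moreover $\widetilde{\oH}_*(\langle L'\rangle)$ corresponds to the orthogonal complement of $V_g$ in $\widetilde{\oH}_*(M_g)$.
\end{lem}

\begin{proof}
Boundary connected sum with $W_{1,1}$ adds a wedge summand $S^n\vee S^n$, and alters the boundary inclusion by pinching off a sphere and mapping it by the Whitehead product. So it suffices to treat $g=0$. Choose a map $S\to M$ from a wedge of $n$-spheres that identifies $\oH_n(S)$ with $V_0$.

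Let $n\ge3$. By Wall's embedding theorem \cite{WallThick}, this map is homotopic to an equivalence onto a compact submanifold $\Theta\subset M$ of codimension zero. As $V_0$ is nondegenerate, $\partial\Theta$ is a rational homology sphere. Drag $\Theta$ along an arc so that it meets $\partial M$ in $\Delta$. Then $M=C\cup_B\Theta$, where $B=\overline{\partial\Theta\setminus\Delta}$ is rationally acyclic. So $M\to M/B=C/B\vee\Theta/B$ is a rational equivalence of simply connected spaces. On $\partial M$ it is the pinch map followed by the wedge of two maps $\partial M/\Delta\to C/B$ and $\Delta/\partial\Delta\to\Theta/B$. The second has cofibre $\Theta/\partial\Theta$, so it represents $\omega_0$. Let $(L',\mu')$ model the first.

Let $n=2$. Then $\widetilde{\oH}_*(M)$ lies in degrees $2$ and $3$, so rationally $M\simeq Y'\vee S$, where $Y'$ is a wedge of spheres with $\oH_2(Y')=R$. We rationalise all targets. Let $r\colon M\to Y'$ be the projection, and let $u\in\oH^2(M,\partial M;V_0)$ be Poincar\'e dual to the inverse of the form, viewed in $V_0\otimes V_0$. We lift $(r,u)$ along $Y'\vee S\to Y'\times K(V_0,2)$. The fibre is $2$-connected with $\pi_3=(R\otimes V_0)\oplus[V_0,V_0]$, so there is one obstruction to extending a lift given on $\partial M$, lying in $\oH^4(M,\partial M;\pi_3)=\pi_3$. For the lift $r|_{\partial M}$, its components are the cup products $r^*x\cup u$ for $x\in\oH^2(Y')$, and $u\cup u$. The former vanish because $r^*x$ is zero on $V_0$. The latter is the inverse of the form, so it is cancelled by adding $\omega_0$ on a pinched-off sphere. The resulting map $M\to Y'\vee S$ is a rational homology equivalence of the required kind.
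\end{proof}

Let $Y_g=\langle L_g\rangle$ and let $\BhAut_\partial(Y_g)$ be the component of $\mu_g$ in the homotopy orbits of $\hAut_*(Y_g)$ acting on $\map_*(\partial M,Y_g)$. The same construction for $M_g$ gives $\BhAut_\partial(M_g)$, and the comparison map is a rationalisation on $\pi_d$ for $d\ge2$ \cite[II.3.11]{HMR}. Put $\cE_g=\pi_1\BhAut_\partial(Y_g)$. The group $\bfG(V_g)(\bfQ)$ acts on $L_g$ fixing $\mu_g$, which makes it a subgroup of $\cE_g$.

Let $\fr d_g$ be the semidirect product $\Der(L_g)\ltimes(\Omega\otimes L_g)$, with differential twisted by $\mu_g$. For a flag $\cF$ of graded subspaces of $\widetilde{\oH}_*(Y_g)$, let $U_\cF\le\cE_g$ and $\fr u_\cF\le\oH_0(\fr d_g)$ consist of the elements that preserve $\cF$ and act trivially on its quotients. The following is a variant of the model in \cite{BerglundBundles}.

\begin{lem}\label{model}
We have $\pi_d\BhAut_\partial(Y_g)\cong\oH_{d-1}(\fr d_g)$ for $d\ge2$. The Lie algebra $\fr u_\cF$ is nilpotent, and $U_\cF\cong\exp\fr u_\cF$ acts unipotently on these groups. For the flags \eqref{flag}, the isomorphisms are compatible with the action of $\bfG(V_g)(\bfQ)$ and with stabilisation.
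\end{lem}

\begin{proof}
Let $\fr m\subset\Der(L_g)$ consist of the derivations of positive degree and the cycles of degree zero that lower $\cF$. The action of $\exp_\bullet\fr m$ on $Y_g$ gives an equivalence onto the components of $\hAut_*(Y_g)$ that act trivially on the quotients of $\cF$. This is the usual derivation model (see \cite{BZ,BS,FFM}).

Put $\fr h=\Omega\otimes L_g$. The simplicial group $\mathcal G=\exp(\Omega_\bullet\otimes\fr h)_0$ is contractible. It acts on $\langle\fr h\rangle$ by gauge transformations, and the orbits are the path components \cite{Hinich}. So the cover of $\BhAut_\partial(Y_g)$ belonging to $U_\cF$ is the classifying space of the stabiliser of $\mu_g$ in $\exp_\bullet\fr m\ltimes\mathcal G$. The stabiliser of a Maurer--Cartan element is the exponential of the cycles for the twisted differential. Here it is $\exp_\bullet$ of the subalgebra $\fr m\ltimes\fr h\subset\fr d_g$. Its homotopy groups are the homology groups of this subalgebra, with the adjoint action of $\oH_0$.

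The construction is natural in automorphisms of $(L_g,\mu_g,\cF)$. It is compatible with stabilisation because $\nu\otimes(\omega_{g+1}-\omega_g)$ commutes with $\fr d_g$.
\end{proof}

A \emph{Schur functor} of degree $\le k$ is a functor $V\mapsto\bigoplus_{w\le k}P(w)\otimes_{\Sigma_w}V^{\otimes w}$. When we call a vector space depending on $g$ a Schur functor of $V_g$, we mean that the $\bfG(V_g)$-action and the stabilisation map are given by functoriality.

\begin{lem}\label{schur}
For $d\ge2$, the space $\oH_{d-1}(\fr d_g)$ is a Schur functor of $V_g$, of degree $\le d$ if $n\ge3$ and of degree $\le3d/2$ if $n=2$. For the flag \eqref{flag}, $\fr u_\cF$ is a Schur functor of $V_g$ of degree $\le1$.
\end{lem}

\begin{proof}
Write $\fr d_g=\Hom(V_g,L_g)\oplus\fr c$ with $\fr c=\Der(L',L_g)\oplus(\Omega\otimes L_g)$, and use the form to identify the first summand with $V_g\otimes L_g$. As $\nu\cdot\Omega=0$, the only term of the differential involving $\omega_g$ is $\theta\mapsto\pm\nu\otimes\theta(\omega_g)$, and it becomes
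\begin{equation}\label{bracket}
v\otimes x\longmapsto\pm\nu\otimes[v,x].
\end{equation}
So the differential is natural in the vector space $V_g$. Hence $\fr d_g=\bigoplus_w\fr d^{(w)}$, where $\fr d^{(w)}$ is a complex of homogeneous Schur functors of degree $w$. We claim that for $w\ge2$ and $k\le(w-2)(n-1)$, the projection
\begin{equation}\label{inj}
\oH_k(\fr d^{(w)})\lra\oH_k\big(\Hom(V_g,L_g^{(w-1)})\big)
\end{equation}
is injective.

Filter the subcomplex $\fr c^{(w)}$ by the connective covers of the $L'$-module $L_g^{(w)}$. For a trivial module, the complex defining $\fr c$ is the mapping cone of the map on cochains induced by $\mu'\colon\partial M\to\langle L'\rangle$. So $\oH_k(\fr c^{(w)})$ is built from subquotients of the groups
\[\oH^i(\langle L'\rangle,\partial M)\otimes\oH_j(L_g^{(w)})\quad\text{with}\quad j+1-i=k.\]
As $j\ge w(n-1)$, only $i\ge2n-1$ occurs. For these $i$, the first factor is $\oH^i(M,\partial M)\cong\oH_{2n-i}(M)$. It vanishes unless $i=2n$, when it is spanned by $\nu$. Thus $\oH_k(\fr c^{(w)})$ is spanned by classes $\nu\otimes x$ with $x\in L_g^{(w)}$ of degree $\le w(n-1)+1$.

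The Lie words in such an $x$ contain at most one letter from $L'$, and that letter has degree one. By the Jacobi identity, $x$ is a sum of brackets $[v,x']$ with $v\in V_g$ and $x'$ a word of the same kind, which is automatically a cycle. By \eqref{bracket}, $\nu\otimes x$ is a boundary in $\fr d_g$. This proves the claim.

The target of \eqref{inj} vanishes for $k<(w-2)(n-1)$. So $\oH_{d-1}(\fr d^{(w)})\ne0$ implies $w\le2+\lfloor(d-1)/(n-1)\rfloor$, which gives the first assertion. For $k=0$ we find that $\oH_0(\fr d_g)$ has degree $\le2$, and that its quadratic part injects into $\Hom(V_g,V_g)$. Now $\fr u_\cF$ is the preimage of the endomorphisms lowering \eqref{flag} under the map of Schur functors
\[\oH_0(\fr d_g)\lra\operatorname{End}\big(\widetilde{\oH}_*(\langle L'\rangle)\oplus V_g\big).\]
These endomorphisms form a subfunctor of degree $\le1$, so $\fr u_\cF$ is a subfunctor with no quadratic part.
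\end{proof}

It remains to compare $\cE_g$ with the actual mapping class groups. Call a homomorphism a \emph{$\bfQ$-isomorphism} if its kernel is finite and every element of the target has a positive power in the image.

\begin{lem}\label{lattice}
For every flag $\cF$, the preimage of $U_\cF$ in $\pi_0\hAut_\partial(M_g)$ maps to $U_\cF$ by a $\bfQ$-isomorphism.
\end{lem}

\begin{proof}
Compare the exact sequence
\[\pi_1\hAut_*(M_g)\to\pi_1\map_*(\partial M,M_g)\to\pi_0\hAut_\partial(M_g)\to\pi_0\hAut_*(M_g)\to[\partial M,M_g]_*\]
with its analogue for $Y_g$. On the first two terms, the comparison map is the rationalisation of a finitely generated nilpotent group, and on the last it is finite-to-one \cite[Ch.\,II]{HMR}. On the fourth it has finite kernel and arithmetic image, by the theorem of Sullivan and Wilkerson \cite[Sect.\,10]{Sullivan}. It follows that the kernel on the middle term is finite.

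Let $u\in U_\cF$. Its image in $\pi_0\hAut_*(Y_g)$ is unipotent, so a power of it comes from $\pi_0\hAut_*(M_g)$. A further power fixes the class of the boundary inclusion, whose orbit lies in a finite fibre. So a power of $u$ is the product of an element coming from $\pi_0\hAut_\partial(M_g)$ and one coming from $\pi_1\map_*(\partial M,Y_g)$. Both lie in $U_\cF$ and have a power in the image. In a nilpotent group, the elements with a power in a given subgroup form a subgroup. So $u$ has a power in the image.
\end{proof}

\begin{prop}\label{groups}
For $g\ge3-c$, the group $\Gamma_g$ is arithmetic in $\bfG(V_g)$. For the flag \eqref{flag} there is a subgroup $U_g=\exp\fr u_g\le U_\cF$, normalised by $\bfG(V_g)(\bfQ)$, such that
\begin{enumerate}
\item $\fr u_g$ is a Schur functor of $V_g$ of degree $\le1$,
\item $\pi_1X'_g$ maps into $U_g\rtimes\bfG(V_g)(\bfQ)\le\cE_g$, and
\item the image $\tau_g$ of $\pi_1T_g$ in $\pi_0\hAut_\partial(M_g)$ maps to $U_g$ by a $\bfQ$-isomorphism.
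\end{enumerate}
\end{prop}

\begin{proof}
In the homotopy case take $U_g=U_\cF$. Then (i) and (iii) are Lemmas~\ref{schur} and~\ref{lattice}, and (ii) holds by definition.

In the block case, an element $f\in\cE_g$ has a relative difference class
\[\eta(f)=(f^{-1})^*\operatorname{ph}(M_g)-\operatorname{ph}(M_g)\in\oH^*(M_g,\partial M_g).\]
The function $\eta$ is a crossed homomorphism, compatible with stabilisation. It vanishes on $\bfG(V_g)(\bfQ)$, because $\operatorname{ph}(M_g)$ is zero on $V_g$ and so is pulled back along the invariant retraction $Y_g\to\langle L'\rangle$. On $\pi_0\hAut_\partial(M_g)$ it is, up to sign, the rationalisation of the normal invariant. The latter is a crossed homomorphism to the finitely generated group $[M_g/\partial,G/O]$, and as $L_{2n+1}(\bfZ)=0$, it vanishes exactly on the classes of diffeomorphisms. So these classes have finite index in the subgroup of $\pi_0\hAut_\partial(M_g)$ on which $\eta$ vanishes.

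Put $U_g=U_\cF\cap\eta^{-1}(0)$. Then (ii) and (iii) follow from the above and Lemma~\ref{lattice}. By the Malcev correspondence, $\fr u_g$ is the kernel of the derivative $\fr u_\cF\to\oH^*(M_g,\partial M_g)$ of $\eta$. This is an equivariant map between Schur functors of $V_g$ of degree $\le1$ which commutes with stabilisation. By Schur's lemma it is a natural transformation, and (i) follows.

In both cases, a unipotent element of $\bfG(V_g)(\bfQ)\le\cE_g$ lies in $U_{\cF'}$ for some flag $\cF'$, and it acts trivially on $Q$. By Lemma~\ref{lattice} and the discussion of $\eta$, a power of it comes from $\pi_1X_g'$. So $\Gamma_g$ contains lattices in the unipotent radicals of two opposite minimal rational parabolic subgroups. As the rational rank is at least two, these generate an arithmetic group \cite{Raghunathan}. Since $\Gamma_g$ also preserves a lattice in $V_g$, it is arithmetic.
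\end{proof}

\section{Stability}\label{sec:stability}

Fix $g\ge3-c$. By Proposition~\ref{groups}, Theorem~\ref{arith} applies to $\Gamma_g$ and $\Gamma_{g+1}$. In particular their first cohomology vanishes with algebraic coefficients. Together with Zariski density, this shows that algebraic representations are closed under subquotients and extensions of modules over these groups. Taking coinvariants is exact on them.

Consider an equivariant map $D_g\to D_{g+1}$ from a graded $\Gamma_g$-module to a graded $\Gamma_{g+1}$-module, both of finite type. Call it \emph{good} if
\begin{enumerate}
\item in each degree $q$, both are algebraic of polynomial degree $\le3q/2$, and
\item the map on coinvariants is bijective in degrees $<2g$ and surjective in degree $2g$.
\end{enumerate}
A good chain map induces a good map on homology. A map of degreewise finitely filtered modules is good if its associated graded is. So if a map of first-quadrant spectral sequences is good on some page, with respect to total degree, then it is good on abutments.

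\begin{lem}\label{good}
The map $\oH_*(T_g)\to\oH_*(T_{g+1})$ is good.
\end{lem}

\begin{proof}
Let $\widetilde X_g$ be the universal cover of $\BhAut_\partial(M_g)$. There is a fibre sequence
\begin{equation}\label{surgery}
\cS_g\lra T_g\lra\widetilde X_g/\tau_g,
\end{equation}
where $\cS_g$ is a point in the homotopy case, and the base point component of the block structure space of $M_g$ in the block case. In the latter case, surgery theory \cite[Sect.\,17A]{WallBook}, \cite[Sect.\,18]{Ranicki} identifies $\cS_g$ rationally with a component of the fibre of the $L$-theory assembly map. So $\oH_*(\cS_g)$ is the free graded commutative algebra $\Sym(\pi_*\cS_g\otimes\bfQ)$, and
\[\pi_k\cS_g\otimes\bfQ\cong\textstyle\bigoplus_{j\equiv2n+k\ (4)}\widetilde{\oH}_j(M_g)\quad\text{for }k\ge1.\]
These isomorphisms are natural for diffeomorphisms and for stabilisation. In particular the monodromy of \eqref{surgery} extends to an action of $U_g\rtimes\bfG(V_g)(\bfQ)$ in which $U_g$ acts unipotently.

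By Lemma~\ref{schur} and Proposition~\ref{groups}, the part of total degree $q$ of
\[D_g=\Lambda^*\fr u_g\otimes\Sym(\pi_*\widetilde X_g\otimes\bfQ)\otimes\oH_*(\cS_g)\]
is a Schur functor of $V_g$, of degree $\le q$ if $n\ge3$ and $\le3q/2$ if $n=2$. By the fundamental theorems of invariant theory, the perfect matchings give a basis of the invariant functionals on $V_g^{\otimes k}$ for $k\le(2-c)\dim V_g$. So stabilisation is bijective on the coinvariants of a Schur functor of degree $\le2(2-c)g$, as in \cite[Lem.\,3.2]{Krannich}. Hence $D_g\to D_{g+1}$ is good.

Quillen's spectral sequence \cite{Quillen} leads from $\Sym(\pi_*\widetilde X_g\otimes\bfQ)$ to $\oH_*(\widetilde X_g)$. Tensoring it with the other two factors shows that stabilisation is good on $\Lambda^*\fr u_g\otimes C_g$, where $C_g=\oH_*(\widetilde X_g)\otimes\oH_*(\cS_g)$. This is the Chevalley--Eilenberg complex of the nilpotent $\fr u_g$-module $C_g$. By Proposition~\ref{groups}(iii) and \cite{Pickel}, its homology is $\oH_*(\tau_g;C_g)$. This identification is $\Gamma_g$-equivariant by Proposition~\ref{groups}(ii), since $U_g$ acts trivially on $\oH_*(\fr u_g;C_g)$. The spectral sequence of the covering $\widetilde X_g\to\widetilde X_g/\tau_g$ now shows that stabilisation is good on $\oH_*(\widetilde X_g/\tau_g;\oH_*(\cS_g))$. The Serre spectral sequence of \eqref{surgery} finishes the proof.
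\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Consider the commutative square
\[\begin{tikzcd}
B^p(V_{g+1})\otimes\oH^q(T_{g+1};\bfC)^{\Gamma_{g+1}}\arrow[r]\arrow[d]&\oH^p(\Gamma_{g+1};\oH^q(T_{g+1};\bfC))\arrow[d]\\
B^p(V_g)\otimes\oH^q(T_g;\bfC)^{\Gamma_g}\arrow[r]&\oH^p(\Gamma_g;\oH^q(T_g;\bfC)).
\end{tikzcd}\]
For $h\in\{g,g+1\}$, Theorem~\ref{arith} shows that the horizontal map in genus $h$ is bijective for $p+q\le N_h$ and injective for $p+q=N_h+1$. Its hypothesis on the coefficients holds: if $n$ is even, $p\ge h$ and $p+q\le N_h$, then $h\ge11$ and $q<h$, so the polynomial degree is at most $3q/2<2h-2$ by Lemma~\ref{good}. By \eqref{forms} and Lemma~\ref{good}, the left map is bijective for $p+q<2g$ and injective for $p+q=2g$.

Since $N_g+1\le\min(2g,N_{g+1})$, the right map is bijective for $p+q\le N_g$ and injective for $p+q=N_g+1$. It is the map of $E_2$-pages for the second fibre sequence in \eqref{fibrations}, so $\oH_i(X'_{g+1},X'_g)=0$ for $i\le N_g+1$. By Lemma~\ref{cancel}, the first fibre sequence has the same base for $g$ and $g+1$. Its relative Serre spectral sequence gives $\oH_i(X_{g+1},X_g)=0$ for $i\le N_g+1$.
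\end{proof}

\section{Unstable classes}\label{sec:sharp}

We produce unstable classes by theta lifting, a method that goes back to Kudla--Millson and Li. Let $g\ge12$ be even and let $\bfG=\bfG(H(g))$. Let $\bfG'$ be $\oO_{2,2}$ if $\epsilon=-1$ and $\Sp_4$ if $\epsilon=1$. The dual pair $(\bfG',\bfG)$ is in the stable range, and we use the following facts about its theta correspondence.
\begin{enumerate}
\item If $\sigma=\bigotimes_v\sigma_v$ occurs in the discrete automorphic spectrum of $\bfG'$, then $\bigotimes_v\theta(\sigma_v)$ is nonzero and occurs in that of $\bfG$ \cite{Li}. If $\sigma_p$ is unramified, then so is $\theta(\sigma_p)$ (see \cite{Rallis}).
\item The infinitesimal character of $\theta(\sigma_\infty)$ is that of $\sigma_\infty$ followed by $(g-2,\dots,1)$ if $\epsilon=-1$, and by $(g-3,\dots,0)$ if $\epsilon=1$ \cite{Przebinda}.
\item A $K'$-type of minimal degree in $\sigma_\infty$ corresponds, in the joint harmonics, to a $K$-type of $\theta(\sigma_\infty)$ \cite{Howe}. For a pair $(\oO_{k,k},\Sp_{2l})$, the $\oO(k)\times\oO(k)$-type with Young diagrams $(a_1,\dots,a_r)$ and $(b_1,\dots,b_s)$ corresponds to the $\operatorname{U}(l)$-type $(a_1,\dots,a_r,0,\dots,0,-b_s,\dots,-b_1)$.
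\end{enumerate}

\begin{lem}\label{extra}
If $G_g\le\Gamma\le\bfG(\bfZ)$, then $\dim\oH^{N_g+1}(\Gamma;\bfC)>\dim B^{N_g+1}(H(g))$.
\end{lem}

\begin{proof}
We first choose a discrete automorphic representation $\sigma$ of $\bfG'$ that is unramified at all primes.

If $\epsilon=-1$, take a cusp form $f\ne0$ of weight $2g$ for $\SL_2(\bfZ)$. View $f\boxtimes1$ as a function on $\oO_{2,2}(\bfZ)\backslash\oO_{2,2}(\bfR)\cong(\SL_2(\bfZ)\backslash\SL_2(\bfR))^2$, and let $\sigma$ be an irreducible summand of the representation it generates. Then $\sigma_\infty$ has infinitesimal character $(g,g-1)$, and its $K'$-type of minimal degree has diagrams $(g)$ and $(g)$. So $\theta(\sigma_\infty)$ contains the $K$-type $(g,0,\dots,0,-g)$. This type occurs in $\Lambda^{2g-2}\fr p$, where it is generated by the top exterior power of $\fr u\cap\fr p$ for $x=(1,0,\dots,0,-1)$.

If $\epsilon=1$, let $\sigma$ come from a nonzero Siegel cusp form of weight $g$ for $\Sp_4(\bfZ)$. One is obtained by multiplying Igusa's cusp form of weight $10$ or $12$ by Eisenstein series. Then $\sigma_\infty$ has infinitesimal character $(g-1,g-2)$, and its $K'$-type of minimal degree is $(g,g)$. So $\theta(\sigma_\infty)$ contains the $K$-type with diagrams $(g,g)$ and $\varnothing$. By the Cauchy formula, this type occurs in $\Lambda^{2g}\fr p=\Lambda^{2g}(\bfC^g\otimes\bfC^g)$.

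In both cases $\pi=\theta(\sigma_\infty)$ is nontrivial and occurs in $L^2(\Gamma\backslash G)$ by (i). By (ii) it has the infinitesimal character of the trivial representation. Hence $\oH^{N_g+1}(\fr g,K;\pi)=\Hom_K(\Lambda^{N_g+1}\fr p,\pi)\ne0$ \cite[II.3.1]{BW}, and the claim follows from \eqref{L2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
For $M=D^{2n}$ we have $X'_g=X_g$ and $G_g\le\Gamma_g\le\bfG(\bfZ)$. The rational Serre spectral sequence of $T_g\to X_g\to\oB\Gamma_g$ collapses at $E_2$ for every $g$ \cite[Cors\,B, D]{BS}. In total degree $N_g+1$, the proof of Theorem~\ref{main} shows that the $E_2$-page for $g+1$ injects into that for $g$, and that the image in the bottom row is $B^{N_g+1}(H(g))$. By Lemma~\ref{extra} this injection is not onto. So $\dim\oH_{N_g+1}(X_g)>\dim\oH_{N_g+1}(X_{g+1})$.
\end{proof}

\begin{nrem}
For arbitrary $M$, let $b=\dim\oH_n(M)$ and consider the flat bundle over $X_g$ whose fibre is $\oH_n(M_g;\bfR)$ modulo the radical of the intersection form. It has a compatible complex structure if $n$ is odd, and a maximal positive subbundle if $n$ is even. The resulting Chern or Pontryagin classes are compatible with stabilisation, and vanish in degrees above $2(g+b)$ for reasons of rank. Yet each of them is nonzero in large genus, since its restriction to the automorphisms of $W_{g,1}$ is nonzero by Theorem~\ref{arith} and the collapse just quoted. So no $M$ has a stable range of slope greater than $2$.
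\end{nrem}

\end{document}
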